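\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\Qbr}{\breve{\mathbb{Q}}_{p}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\eqd}{\stackrel{\mathrm{def}}{=}}

\begin{document}

\title{Heights and ramification in isogeny classes of motives}
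\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show unconditionally that on the geometric isogeny class of a pure motive over a number field, Kato's height is comparable to the logarithmic root discriminant of the field of definition, and takes finitely many values below any bound.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}

Faltings's proof of the isogeny theorem \cite{Fa83} depends on knowing how the height of an abelian variety changes under an isogeny. The change is a sum of local terms. They are degrees of finite flat group schemes, for which Fargues built a Harder-Narasimhan theory \cite{Fg10}. Cornut and Peche Irissarry \cite{CP} extended this degree and this theory to Breuil-Kisin-Fargues modules (BKF-modules) of arbitrary weights. The corresponding global invariant is Kato's height of a motive \cite{Ka}, which Koshikawa \cite{Ko} proved to be bounded on isogeny classes over a fixed number field.

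Over $\overline{\Q}$ the height is usually unbounded on an isogeny class, and one wants to know how it grows. Szpiro and Ullmo \cite{SU} answered this for elliptic curves without complex multiplication, using Serre's open image theorem. Kisin and Mocz \cite{KM} proved a Northcott property for abelian varieties which satisfy the Mumford-Tate conjecture. Lin \cite{Lin} proved a finiteness theorem for the heights of motives of any weight, assuming the adelic Mumford-Tate conjecture. All these results start from a large Galois image, which is not known for a general motive.

We show that the order of growth of the height can be found without knowing the Galois image. It is governed by ramification alone.

\subsection{Overview}

Section~\ref{sec:local} is local. We compare the lattice which defines the height with a simpler one, cut out by the Hodge-Tate filtration, and we relate the ramification of a $\Z_{p}$-lattice to the size of the Sen operator on it. Section~\ref{sec:global} is global. Its main result, theorem~\ref{thm:main}, bounds the Sen operator by the height. This is a quantitative form of a familiar feature of Harder-Narasimhan theories: morphisms between semi-stable objects of equal slope are strict. Section~\ref{sec:proofs} deduces the theorems below.

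\subsection{Results}

Let $X$ be a smooth projective variety over a number field $K$. Fix $w\geq0$, set $V_{p}=H^{w}(X_{\overline{K}},\Q_{p})$ and let $T_{p}^{0}\subset V_{p}$ be the image of $H^{w}(X_{\overline{K}},\Z_{p})$. More generally, $(V_{p},T_{p}^{0})_{p}$ may be any system as in~\ref{sub:axioms}.

The \emph{geometric isogeny class} of $T^{0}$ is the set of all families $T=(T_{p})_{p}$ of $\Z_{p}$-lattices $T_{p}\subset V_{p}$ with $T_{p}=T_{p}^{0}$ for almost all $p$. The stabilizer of $T$ in $G_{K}$ is open. Let $K_{T}$ be its fixed field, with root discriminant
\[
\rd(K_{T})=\left|\mathrm{disc}(K_{T})\right|^{1/[K_{T}:\Q]}.
\]
Let $h(T)$ be Kato's height, with the Breuil-Kisin integral structures of \cite{Ko}, normalized by $h(T^{0})=0$. We recall it in definition~\ref{def:height}. When $X$ is an abelian variety and $w=1$, it is the difference of stable Faltings heights.

\begin{thm}\label{thm:A}
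There is a constant $c\geq1$ such that for every $T$,
\[
c^{-1}\log\rd(K_{T})-c\leq h(T)\leq c\log\rd(K_{T})+c.
\]
\end{thm}

\begin{thm}\label{thm:B}
For every real number $B$, the function $h$ takes only finitely many values $\leq B$ on the geometric isogeny class.
\end{thm}

Theorem~\ref{thm:B} removes the adelic Mumford-Tate conjecture from the finiteness of heights studied in \cite{Lin}. We also determine when there are finitely many lattices of bounded height, up to homothety. Let $N_{p}\subset GL(V_{p})$ be the closed subgroup generated by the images of all inertia groups above $p$, and let $\mathfrak{n}_{p}\subset\End(V_{p})$ be the span of the Lie algebras of these images. Let $\deg(T)$ be the smallest index in $T^{0}$ of a sublattice $aT$ with $a\in\Q^{\times}$.

\begin{thm}\label{thm:C}
The following conditions are equivalent:
\begin{enumerate}
\item For every $B$, the $T$ with $h(T)\leq B$ form finitely many $\Q^{\times}$-orbits.
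\item There is a $c\geq1$ such that $h(T)\geq c^{-1}\log\deg(T)-c$ for all $T$.
\item Each $V_{p}$ is irreducible under $\mathfrak{n}_{p}$, and $T_{p}^{0}/pT_{p}^{0}$ is irreducible under $N_{p}$ for almost all $p$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:D}
Suppose that the Hodge numbers $h^{i,w-i}$ have greatest common divisor $1$. Suppose that for every finite extension $K'$ of $K$, the group $G_{K'}$ acts absolutely irreducibly on every $V_{p}$ and on almost every $T_{p}^{0}/pT_{p}^{0}$. Then the conditions of theorem~\ref{thm:C} hold.
\end{cor}

\begin{rem}
We do not prove a Northcott property for the motives themselves in general. Theorems~\ref{thm:A} and~\ref{thm:C} show what such a statement has to contain. Beyond irreducibility or semi-simplicity, it must exclude infinite towers of fields $K_{T}$ with bounded root discriminant. This is a problem of the same kind as the unramified Fontaine-Mazur conjecture.
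\end{rem}

\subsection{Sources}

The determinant argument of lemma~\ref{lem:balance} is due to Faltings \cite{Fa83}, and Koshikawa \cite{Ko} adapted it to motives. For $G_{K}$-stable lattices, proposition~\ref{prop:flat} is essentially Koshikawa's theorem. Approximating the height by Hodge-Tate lattices and averaging over Galois conjugates are ideas from \cite{Ko,KM,Lin}. The proof of proposition~\ref{prop:lower} is the usual descent argument for Harder-Narasimhan filtrations. The main new ingredients are proposition~\ref{prop:gap} and theorem~\ref{thm:main}.

\subsection{Notations}

\subsubsection{Fields}

For a prime $p$, we set $C=\mathbb{C}_{p}$, with ring of integers $\OO$ and valuation $v(p)=1$. We let $\Qbr\subset C$ be the fraction field of $W=W(\overline{\F}_{p})$. For $s\in\mathbb{R}$, we write $p^{s}\OO=\{x\in C:v(x)\geq s\}$. The elements $\xi$ and $\mu$ of $A_{\inf}$ are those of \cite{BMS,CP}, and $t=\log(1+\mu)\in B_{dR}^{+}$. The images in $C$ of $t/\xi$ and $\varphi^{-1}(\mu)$ both have valuation $1/(p-1)$.

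\subsubsection{Lattices\label{sub:lattices}}

For $\OO$-lattices $A$ and $B=gA$ in a $C$-vector space, set $[A:B]=v(\det g)$. If $B\subset A$, then $[A:B]\geq0$ and $p^{[A:B]}A\subset B$. We say that $A$ and $B$ are \emph{$s$-close} if $p^{s}A\subset B$ and $p^{s}B\subset A$. They then induce $s$-close lattices on every subquotient, and $\left|[A:B]\right|$ is at most $s$ times the dimension.

For a $\Z_{p}$-lattice $\Lambda$ we write $\Lambda_{\OO}=\Lambda\otimes\OO$. This operation commutes with finite sums and intersections. Indices of lattices over $\Z_{p}$, or over other subrings of $\OO$, are computed after extending scalars to $\OO$. A \emph{step} is a pair of $\Z_{p}$-lattices $\Lambda'\subset\Lambda$ with $p\Lambda\subset\Lambda'$. For any two lattices $\Lambda^{0}$ and $\Lambda$, the lattices $\Lambda+p^{j}\Lambda^{0}$ with $j\in\Z$ form a chain of steps from a multiple of $\Lambda^{0}$ to $\Lambda$.

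\section{Local heights\label{sec:local}}

In this section $F\subset C$ is a finite extension of $\Qbr$. Lattices are not assumed to be Galois stable unless we say so. The constants implied by $O(1/p)$ depend only on the integers $n$ and $w$ below.

\subsection{Two lattices in a line}

\subsubsection{~\label{sub:sen}}

Let $U$ be a semi-stable representation of $G_{F}$ and $D=D_{dR}(U)$. Its Hodge-Tate decomposition is
\[
U_{C}=\bigoplus_{i}U^{i},\qquad U^{i}=\Gr^{i}D\otimes_{F}Ct^{-i}.
\]
The \emph{weights} of $U$ are the $i$ with $U^{i}\neq0$. Let $\Theta$ be the endomorphism of $U_{C}$ which acts by $i$ on $U^{i}$. Up to sign it is the Sen operator, and it commutes with the semi-linear action of $G_{F}$. By Sen's theorem \cite{Sen}, the Lie algebra of the image of $G_{F}$ is the smallest $\Q_{p}$-subspace of $\End(U)$ whose $C$-span contains $\Theta$.

The Hodge-Tate filtration is $U_{\leq i}=\oplus_{j\leq i}U^{j}$. For a lattice $\Lambda\subset U$, let $\Gr_{i}\Lambda\subset U^{i}$ be the image of $\Lambda_{\OO}\cap U_{\leq i}$, and set
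\[
\theta(\Lambda)\eqd\min\left\{ s\geq0:\Theta\Lambda_{\OO}\subset p^{-s}\Lambda_{\OO}\right\} .
\]
Plainly $\theta(p\Lambda)=\theta(\Lambda)$ and $\theta(\Lambda+\Lambda')\leq\max\{\theta(\Lambda),\theta(\Lambda')\}$.

\subsubsection{~}

Let now $V$ be semi-stable of dimension $n$ with weights in $[0,w]$, and let $D=D_{dR}(V)$. By Fargues's theorem \cite[\S4.3]{BMS}, \cite[\S3]{CP}, a lattice $T\subset V$ and the $B_{dR}^{+}$-lattice $\Xi=D\otimes_{F}B_{dR}^{+}$ determine a finite free BKF-module $M(T)$ with $M(T)\otimes B_{dR}^{+}=\Xi$, functorially in $T$. Thus $T_{dR}=M(T)/\xi M(T)$ is an $\OO$-lattice in $D_{C}$. We equip it with the induced filtration. The line
\[
\LL\eqd\bigotimes_{i}(\det\Gr^{i}D_{C})^{\otimes i}=\bigotimes_{i=1}^{w}\det\Fil^{i}D_{C}
\]
contains the two lattices
\[
\LL_{dR}(T)\eqd\bigotimes_{i}(\det\Gr^{i}T_{dR})^{\otimes i}\quad\mbox{and}\quad\LL_{HT}(T)\eqd\bigotimes_{i}(\det t^{i}\Gr_{i}T)^{\otimes i}.
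\]
We set $\tau(T)=[\LL_{dR}(T):\LL_{HT}(T)]$. If $p^{r}T'\subset T\subset T'$, then by functoriality
\begin{equation}\label{eq:lip}
0\leq[\LL_{dR}(T'):\LL_{dR}(T)]\leq r\sum_{i}i\dim\Gr^{i}D.
\end{equation}

\subsection{Breuil-Kisin modules}

\subsubsection{~\label{sub:BK}}

Let $L\subset C$ be a finite extension of $F$. Choose a uniformizer $\pi$, with Eisenstein polynomial $E\in\mathfrak{S}=W[[u]]$, and map $\mathfrak{S}$ to $A_{\inf}$ by $u\mapsto[\pi^{\flat}]$. Then $E$ generates $\xi A_{\inf}$. Kisin \cite{Ki} attaches to a $G_{L}$-stable lattice $T\subset V$ a finite free $\mathfrak{S}$-module $\MM=\MM(T)$, covariantly in $T$, with $E^{w}\MM\subset\varphi^{\ast}\MM\subset\MM$. We use three known facts.
\begin{enumerate}
\item[(BK1)] We have $\varphi^{\ast}\MM\otimes A_{\inf}=M(T)$ and
\[
\varphi^{-1}(\mu)^{w}(T\otimes A_{\inf})\subset\MM\otimes A_{\inf}\subset T\otimes A_{\inf}.
\]
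See \cite[\S3.2]{Li07}, \cite[\S4.4]{BMS} and \cite{Gao}. In particular $\MM/E\MM\otimes_{\OO_{L}}\OO$ is a lattice in $V_{C}$ which is $\frac{w}{p-1}$-close to $T_{\OO}$.
\item[(BK2)] This lattice is stable under $\pi E'(\pi)\Theta$. See \cite{GL,GMW}.
\item[(BK3)] A $p$-adic limit of lattices in semi-stable representations of $G_{L}$ with weights in $[0,w]$ is again such a lattice. There is an integer $\mathfrak{c}=\mathfrak{c}(L,w)$ such that any morphism between the Galois modules of two torsion Breuil-Kisin modules of height $\leq w$, multiplied by $p^{\mathfrak{c}}$, comes from a morphism of these modules. These are the main theorem and theorem 2.4.2 of \cite{Li07}.
\end{enumerate}
Let $\delta(L)=v(E'(\pi))$ be the valuation of the different of $L/\Qbr$. By (BK1) and (BK2),
\begin{equation}\label{eq:different}
\theta(T)\leq\delta(L)+w+1\qquad\mbox{if }T\mbox{ is stable under }G_{L}.
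\end{equation}

\begin{prop}\label{prop:tau}
For every lattice $T\subset V$, we have $\tau(T)\geq-O(1/p)$.
\end{prop}
\begin{proof}
Choose $L$ such that $T$ is $G_{L}$-stable and set $P^{i}=\varphi^{\ast}\MM\cap E^{i}\MM$. Let $Y^{i}$ be the image of $P^{i}$ in $\varphi^{\ast}\MM/E\varphi^{\ast}\MM$, and let $X_{i}$ be the image of $E^{-i}P^{i}$ in $\MM/E\MM$. These are finite free $\OO_{L}$-modules, with $Y^{w+1}=0$, $X_{-1}=0$ and $X_{w}=\MM/E\MM$. Since $\mathfrak{S}\rightarrow B_{dR}^{+}$ is flat, $P^{i}$ spans $\Xi\cap\xi^{i}(V\otimes B_{dR}^{+})$. Hence $Y^{i}$ spans $\Fil^{i}D_{C}$ and $X_{i}$ spans $V_{\leq i}$. Division by $E^{i}$ gives isomorphisms
\[
Y^{i}/Y^{i+1}\simeq P^{i}/(P^{i+1}+EP^{i-1})\simeq X_{i}/X_{i-1}.
\]
Over $C$, these are the Hodge-Tate isomorphisms $\Gr^{i}D_{C}\simeq V^{i}$ with $E$ in place of $t$. Determinants of finitely generated $\OO_{L}$-modules are multiplicative in exact sequences, so we obtain an equality of lattices
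\begin{equation}\label{eq:nygaard}
\bigotimes_{i=1}^{w}\det Y^{i}=\bigotimes_{i=0}^{w-1}\left(\det X_{w}\otimes(\det X_{i})^{-1}\right).
\end{equation}
Extend scalars to $\OO$. Replacing each $Y^{i}$ by its saturation enlarges the left hand side to $\LL_{dR}(T)$. Replacing each $X_{i}$ by its saturation shrinks the right hand side to a lattice which is $O(1/p)$-close to $\LL_{HT}(T)$, by (BK1) and $v(t/\xi)=1/(p-1)$. Therefore
\begin{equation}\label{eq:tau0}
\tau(T)=\tau_{0}(T)+O(1/p),
\end{equation}
where $\tau_{0}(T)\geq0$ is the sum of the indices of these $Y^{i}$ and $X_{i}$ in their saturations.
\end{proof}

\begin{rem}
Let $T'\subset T$. The index between the lattices (\ref{eq:nygaard}) attached to $T$ and $T'$ is $-\deg_{t}(M(T)/M(T'))$, where $\deg_{t}$ is the degree on torsion BKF-modules of \cite[\S2.4]{CP}. Up to the saturation of the $Y^{i}$, that degree is thus the local variation of Kato's height. We shall not use this formula.
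\end{rem}

\begin{prop}\label{prop:rigid}
Fix $L$, with absolute ramification index $e$.
\begin{enumerate}
\item The function $\tau$ is bounded on the $G_{L}$-stable lattices of $V$.
\item There is an $m\geq1$ with the following property. For every step $T'\subset T$ of $G_{L}$-stable lattices, the number $[\LL_{dR}(T):\LL_{dR}(T')]$ lies in $\frac{1}{e}\Z$ and depends only on the isomorphism class of the pair of $G_{L}$-modules $T'/p^{m}T\subset T/p^{m}T$.
\end{enumerate}
\end{prop}
\begin{proof}
The index lies in $\frac{1}{e}\Z$ because it is computed on $\OO_{L}$-modules, namely the saturations of the $Y^{i}$.

Consider a sequence of steps $T_{j}'\subset T_{j}$ of stable lattices, with adapted bases. The image of $G_{L}$ in $GL(V)$ is a compact $p$-adic Lie group, so it is topologically finitely generated. Along a subsequence, the matrices of the action therefore converge, to those of a step $T_{\infty}'\subset T_{\infty}$. By (BK3) the limit is semi-stable. It has the same character as $V$, hence the same weights with the same multiplicities. We claim that for $j\gg0$ in such a convergent sequence, $\tau_{0}(T_{j})$ and $[\LL_{dR}(T_{j}):\LL_{dR}(T_{j}')]$ are equal to their values at the limit.

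This implies the proposition. Indeed $(1)$ follows by (\ref{eq:tau0}). If no $m$ satisfied $(2)$, there would be two sequences of steps, isomorphic modulo $p^{j}$ and with different indices. With matching bases, they would have a common limit along a subsequence, contradicting the claim.

To prove the claim, let $f:T_{j}/p^{k+\mathfrak{c}}\simeq T_{\infty}/p^{k+\mathfrak{c}}$ be an isomorphism of Galois modules, viewed as an isomorphism of \'etale $\varphi$-modules. By (BK3), $p^{\mathfrak{c}}f$ maps $\MM(T_{j})/p^{k+\mathfrak{c}}$ into $\MM(T_{\infty})/p^{k+\mathfrak{c}}$. Its image is killed by $p^{k}$, so it lies in $p^{\mathfrak{c}}\MM(T_{\infty})/p^{k+\mathfrak{c}}$. Thus $f$ maps $\MM(T_{j})/p^{k}$ into $\MM(T_{\infty})/p^{k}$, and onto it by symmetry. The same applies to the $T_{j}'$, compatibly with the inclusions. In suitable bases, the Frobenius matrices of $\MM(T_{j})$ and $\MM(T_{j}')$ and the matrix of $\MM(T_{j}')\rightarrow\MM(T_{j})$ therefore converge $p$-adically.

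Now let a sequence of matrices over a complete discrete valuation ring converge to a matrix of the same rank. Then the elementary divisors are eventually constant, while the kernels and the saturated images have convergent bases. Apply this first to the $W$-linear maps
\[
\varphi^{\ast}\MM/E^{w+1}\varphi^{\ast}\MM\rightarrow\MM/E^{i}\MM\qquad(0\leq i\leq w),
\]
whose kernels are the images of the $P^{i}$. Apply it next to the maps from these kernels to $\varphi^{\ast}\MM/E\varphi^{\ast}\MM$ and $\MM/E\MM$ whose images are $Y^{i}$ and $X_{i}$. All the ranks are determined by the weights. The claim follows.
\end{proof}

\subsection{The Fontaine-Laffaille range}

\subsubsection{~\label{sub:FL}}

Suppose that $F=\Qbr$, and that $U$ is crystalline with weights in a fixed interval of length $a\leq p-2$. By \cite{FL}, stable lattices $\Lambda\subset U$ correspond to strongly divisible $W$-lattices $\DD(\Lambda)\subset D$, compatibly with inclusions, scalars and duality. For a step $\Lambda'\subset\Lambda$ of stable lattices with quotient $S$, set
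\[
m_{i}(S)\eqd[\Gr^{i}\DD(\Lambda):\Gr^{i}\DD(\Lambda')]\quad\mbox{and}\quad d(S)\eqd\sum_{i}i\,m_{i}(S).
\]
The Fontaine-Laffaille functor is exact and fully faithful, and its simple objects are known. This gives the following standard properties. The $m_{i}(S)$ depend only on the $G_{F}$-module $S$, they are additive in $S$, and their sum is $\dim S$. The group $G_{F}$ acts on $\det S$ by $\chi^{-d(S)}$, where $\chi$ is the cyclotomic character. If only one $m_{i}(S)$ is nonzero, then $G_{F}$ acts on $S$ by the scalar $\chi^{-i}$. Finally, for $U=V$ and a stable lattice $T$, we have $T_{dR}=\DD(T)\otimes\OO$, by the comparison of Breuil-Kisin modules with strongly divisible modules \cite{Li08}.

\begin{lem}\label{lem:close}
For a stable lattice $\Lambda\subset U$, the lattices $\Lambda_{\OO}$ and $\oplus_{i}\Gr^{i}\DD(\Lambda)\otimes\OO t^{-i}$ are $\frac{a}{p-1}$-close.
\end{lem}
\begin{proof}
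After a twist, the weights lie in $[0,a]$. By construction of the correspondence, $t^{a}\Lambda\subset\Fil^{a}(\DD(\Lambda)\otimes A_{\mathrm{crys}})$. Since $\Gr^{j}A_{\mathrm{crys}}=\OO\xi^{j}$ for $j<p$, we get
\[
\Lambda\subset\bigoplus_{i}\Gr^{i}\DD(\Lambda)\otimes\OO\xi^{a-i}t^{-a}\subset p^{-\frac{a}{p-1}}\bigoplus_{i}\Gr^{i}\DD(\Lambda)\otimes\OO t^{-i}.
\]
The same argument for the dual lattice gives the other inclusion.
\end{proof}

\noindent In particular the projectors $U_{C}\rightarrow U^{i}$ map $\Lambda_{\OO}$ into $p^{-2a/(p-1)}\Lambda_{\OO}$. For a stable lattice $T\subset V$, we have $\theta(T)=O(1/p)$ and $\tau(T)=O(1/p)$. The first estimate has a strong converse.

\begin{prop}\label{prop:gap}
Suppose that $F=\Qbr$, that $V$ is crystalline and that $p$ is large in terms of $n$ and $w$. Then a lattice $T\subset V$ is $G_{F}$-stable if and only if $\theta(T)\leq\frac{1}{2}$.
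\end{prop}
\begin{proof}
We have just seen the direct implication. For the converse, join a stable lattice to $T$ as in~\ref{sub:lattices}. Every lattice in the chain satisfies $\theta\leq\frac{1}{2}$. By induction we may assume that $T\subset T_{1}$ is a step with $T_{1}$ stable. Choose a basis $(e_{1},\cdots,e_{n})$ of $T_{1}$ such that $(e_{1},\cdots,e_{k},pe_{k+1},\cdots,pe_{n})$ is a basis of $T$. The matrix of $\Theta$ in this basis has entries of valuation $\geq-O(1/p)$. For $b\leq k<b'$, the coefficient of $e_{b'}$ in $\Theta e_{b}$ has valuation $\geq\frac{1}{2}$.

Let $\Lambda=\bigwedge^{k}T_{1}$. It is a stable lattice in a crystalline representation with weights in $[0,kw]$. For $x=e_{1}\wedge\cdots\wedge e_{k}$, we obtain
\[
\Theta x\in\lambda x+p^{1/2}\Lambda_{\OO}\quad\mbox{with}\quad v(\lambda)\geq-O(1/p).
\]
Since $\prod_{i=0}^{kw}(\Theta-i)=0$, the product $\prod_{i=0}^{kw}(\lambda-i)$ has valuation at least $\frac{1}{2}-O(1/p)$. The integers $0,\cdots,kw$ are distinct modulo $p$, so $v(\lambda-i)\geq\frac{1}{3}$ for one of them. Hence $x$ belongs to
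\[
\Lambda'\eqd\left\{ z\in\Lambda:(\Theta-i)z\in p^{1/3}\Lambda_{\OO}\right\} .
\]
This lattice contains $p\Lambda$. It is stable, because $\Theta$ commutes with the semi-linear Galois action.

Let $j\neq i$ be a weight and $z\in\Gr^{j}\DD(\Lambda')t^{-j}$. By lemma~\ref{lem:close} for $\Lambda'$,
\[
z=(j-i)^{-1}(\Theta-i)z\in p^{1/3-O(1/p)}\Lambda_{\OO}.
\]
By the same lemma for $\Lambda$, the coordinates of $t^{j}z$ in a basis of $\Gr^{j}\DD(\Lambda)$ have positive valuation. They lie in $W$, so they are divisible by $p$. Thus $m_{j}(\Lambda'/p\Lambda)=0$ for all $j\neq i$, and $G_{F}$ acts on $\Lambda'/p\Lambda$ by scalars. It then stabilizes the line spanned by $x$ in $\Lambda/p\Lambda$, hence the subspace $T/pT_{1}$ of $T_{1}/pT_{1}$.
\end{proof}

\section{Global heights\label{sec:global}}

\subsection{Definitions}

\subsubsection{~\label{sub:axioms}}

We are given representations $\rho_{p}:G_{K}\rightarrow GL(V_{p})$ of dimension $n\geq1$ with stable lattices $T_{p}^{0}$. We assume that after a finite extension of $K$, the following holds for some finite set $\Sigma$ of primes.
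\begin{enumerate}
\item[(H1)] At every place above $p$, $V_{p}$ is semi-stable, and crystalline if $p\notin\Sigma$. Its weights lie in $[0,w]$, with fixed multiplicities $n_{i}=h^{i,w-i}$ such that $\sum in_{i}=nw/2$.
\item[(H2)] At a finite place not above $p$, inertia acts unipotently on $V_{p}$, and trivially if the place is not above $\Sigma$.
\item[(H3)] At a finite place $\lambda$ not above $\Sigma\cup\{p\}$, the characteristic polynomial of the geometric Frobenius is rational and independent of $p$. Its complex roots have absolute value $(N\lambda)^{w/2}$.
\end{enumerate}
For $H^{w}(X_{\overline{K}},\Q_{p})$, this follows from the $p$-adic comparison theorems, Hodge symmetry, de Jong's alterations \cite{Be} and the Weil conjectures.

A finite extension $K'$ of $K$ changes neither $h$ nor $\mathfrak{n}_{p}$, it changes $N_{p}$ for finitely many $p$ only, and
\[
\rd(K_{T})\leq\rd(K'K_{T})\leq\rd(K')\rd(K_{T}).
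\]
We may thus assume that (H1--H3) hold over $K$. Set $\kappa=[K:\Q]$ and $G_{p}=\rho_{p}(G_{K})$. From now on, implied constants and the meaning of ``$p$ is large'' depend on these data. They never depend on $p$ or on a variable lattice.

\subsubsection{~}

The embeddings $\iota:\overline{K}\hookrightarrow C$ form a torsor under $\mathrm{Gal}(\overline{K}/\Q)$, with a Haar probability measure $d\iota$. There are $\kappa$ orbits of $G_{K}$, each of measure $1/\kappa$. Every $\iota$ turns $V_{p}$ into a representation of $G_{F}$ with $F=\iota(K)\Qbr$, acting through an inertia group $I_{\iota}\subset G_{K}$. We add an index $\iota$ to the objects of section~\ref{sec:local}. For $g\in G_{K}$, we have $\Theta_{\iota g}=\rho_{p}(g)^{-1}\Theta_{\iota}\rho_{p}(g)$ and $\theta_{\iota g}(T)=\theta_{\iota}(gT)$, and similarly for the other invariants of a lattice. These invariants are therefore locally constant in $\iota$.

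\begin{defn}\label{def:height}
For a lattice $T\subset V_{p}$, we set $\theta_{p}(T)=\max_{\iota}\theta_{\iota}(T)$ and
\[
h_{p}(T)\eqd\int\left([\LL_{dR,\iota}(T):\LL_{dR,\iota}(T_{p}^{0})]-\frac{w}{2}[T:T_{p}^{0}]\right)d\iota.
\]
For $T=(T_{p})_{p}$ in the geometric isogeny class, $h(T)\eqd\sum_{p}h_{p}(T_{p})\log p$.
\end{defn}

\noindent Kato's height is the normalized arithmetic degree of $\otimes_{i}(\det\Gr^{i}H_{dR}^{w})^{\otimes i}$. The first term of the integrand is the change of its integral structure. The second is the change of its archimedean metrics, which are normalized by the Betti lattice. By (H1) we have $h_{p}(pT)=h_{p}(T)$, and by (\ref{eq:lip}),
\begin{equation}\label{eq:hlip}
\left|h_{p}(T)-h_{p}(T')\right|\leq rnw/2\qquad\mbox{if }p^{r}T'\subset T\subset T'.
\end{equation}

\subsubsection{~}

Let $(U,\Lambda^{0},u)$ be either $(V_{p},T_{p}^{0},w)$ or $(\End(V_{p}),\End(T_{p}^{0}),0)$. For a lattice $\Lambda\subset U$, define
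\[
\eta_{\iota}(\Lambda)\eqd\sum_{i}\left(i-\frac{u}{2}\right)[\Gr_{i,\iota}\Lambda:\Gr_{i,\iota}\Lambda^{0}]\quad\mbox{and}\quad\eta(\Lambda)\eqd\int\eta_{\iota}(\Lambda)\,d\iota.
\]
The function $\eta$ is $G_{p}$-invariant. For $T\subset V_{p}$,
\begin{equation}\label{eq:heta}
h_{p}(T)=\eta(T)+\int\left(\tau_{\iota}(T)-\tau_{\iota}(T_{p}^{0})\right)d\iota\geq\eta(T)-O(1/p),
\end{equation}
by proposition~\ref{prop:tau} for $T$, and lemma~\ref{lem:close} for $T_{p}^{0}$ when $p$ is large.

\subsection{Lattices stable under inertia}

A closed normal subgroup $N$ of $G_{p}$ will be called \emph{inertial} if it contains an open subgroup of every $\rho_{p}(I_{\iota})$. For instance $N_{p}$ and $G_{p}$ are inertial.

\begin{lem}\label{lem:proj}
Let $N$ be inertial. There is a constant $a(N)$ such that for every $\iota$ and every $N$-stable lattice $\Lambda\subset U$, the projectors $U_{C}\rightarrow U_{\iota}^{i}$ map $\Lambda_{\OO}$ into $p^{-a(N)}\Lambda_{\OO}$. We may take $a(G_{p})=O(1/p)$.
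\end{lem}
\begin{proof}
Let $R$ be the $\Z_{p}$-span of the image of $N$ in $\End(U)$. The algebra $R[\frac{1}{p}]$ contains the Lie algebras of the inertia groups. By Sen's theorem, $R\otimes C$ contains $\Theta_{\iota}$, hence the projectors. These form finitely many orbits under $G_{p}$, which normalizes $R$. They thus all lie in $p^{-a}R\otimes\OO$ for some $a$. For large $p$, lemma~\ref{lem:close} gives the last claim.
\end{proof}

\noindent For an $N$-subquotient $S$ of $U$, let $d_{\iota}(S)$ be the trace of $\Theta_{\iota}$ on $S_{C}$. For large $p$ and an $N_{p}$-subquotient $S$ of $\Lambda^{0}/p\Lambda^{0}$, let $d_{\iota}(S)$ be as in~\ref{sub:FL}. In both cases $d_{\iota}(S)$ is an integer, which is additive in $S$ and depends only on its isomorphism class.

\begin{lem}\label{lem:balance}
In both cases, $\int d_{\iota}(S)\,d\iota=\frac{u}{2}\dim S$.
\end{lem}
\begin{proof}
We may assume that $S$ is irreducible. It is then a constituent of an irreducible $G_{p}$-subquotient $S'$. By Clifford's theorem, $S'$ is a direct sum of conjugates of $S$. The integral is unchanged by conjugation, so we may replace $S$ by $S'$.

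Let $\psi$ be the character of $G_{\Q}$ obtained by composing $\det S'$ with the transfer, and let $m=\kappa\int d_{\iota}(S')\,d\iota\in\Z$. By (H2), $\psi$ is unramified outside $p$. By local class field theory, $\psi=\chi^{-m}$ on an open subgroup of the inertia group at $p$ in the first case, and on the whole of it in the second. Thus $\psi\chi^{m}$ has finite order in the first case, and is trivial in the second.

Fix a prime $\ell\notin\Sigma\cup\{p\}$ which splits completely in $K$, the same one for all large $p$. The value of $\psi$ on the geometric Frobenius at $\ell$ is a product $\alpha$ of $\kappa\dim S'$ Frobenius eigenvalues of $U$ at places above $\ell$, or the reduction of such a product. By (H3), $\alpha$ is algebraic with all absolute values equal to $\ell^{\kappa u\dim S'/2}$. In the first case $\alpha/\ell^{m}$ is a root of unity, which proves the lemma. In the second, $\alpha\equiv\ell^{m}$ modulo a prime above $p$. But $\alpha$ and $m$ range over finite sets which do not depend on $p$. Hence $\alpha=\ell^{m}$ for large $p$, and we conclude in the same way.
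\end{proof}

\begin{prop}\label{prop:flat}
Let $N$ be inertial.
\begin{enumerate}
\item The function $\eta$ is bounded on the $N$-stable lattices of $U$.
\item The function $h_{p}$ takes finitely many values on the $N$-stable lattices of $V_{p}$.
\item If $p$ is large, then $\eta=O(1/p)$ on the $N_{p}$-stable lattices of $U$, and $h_{p}=0$ on those of $V_{p}$.
\end{enumerate}
\end{prop}
\begin{proof}
$(1)$ Let $S_{1},\cdots,S_{r}$ be the graded pieces of a Jordan-H\"older filtration of the $N$-module $U$. Each $S_{j}$ has finitely many $N$-stable lattices up to homothety. So for an $N$-stable $\Lambda$, there are integers $k_{j}$ such that $\Lambda$ and $p^{-k_{j}}\Lambda^{0}$ induce $b$-close lattices on $S_{j}$, with $b$ independent of $\Lambda$.

By lemma~\ref{lem:proj}, $\Lambda_{\OO}$ and $\Lambda_{\OO}^{0}$ are $a(N)$-close to lattices which are graded for the decomposition $U_{C}=\oplus U_{\iota}^{i}$. Our filtration is graded too, and indices are additive along it. We obtain
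\[
\eta_{\iota}(\Lambda)=\sum_{j}k_{j}\left(d_{\iota}(S_{j})-\frac{u}{2}\dim S_{j}\right)
\]
up to an error which is bounded independently of $\Lambda$ and $\iota$. The sum has integral zero by lemma~\ref{lem:balance}.

$(2)$ Choose representatives $\iota_{1},\cdots,\iota_{\kappa}$ of the $G_{K}$-orbits of embeddings. For each of them, apply proposition~\ref{prop:rigid} to the open subgroup of $I_{\iota_{a}}$ which maps into $N$. Since $G_{p}$ permutes the $N$-stable lattices, $\tau_{\iota}$ is bounded on them uniformly in $\iota$. Then $h_{p}$ is bounded on them, by $(1)$ and (\ref{eq:heta}).

It remains to bound the denominators. By~\ref{sub:lattices}, it suffices to do so for $h_{p}(T)-h_{p}(T')$, where $T'\subset T$ is a step of $N$-stable lattices. Up to a half-integer, this difference equals
\[
\frac{1}{\kappa}\sum_{a=1}^{\kappa}\int_{G_{p}}[\LL_{dR,\iota_{a}}(gT):\LL_{dR,\iota_{a}}(gT')]\,dg.
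\]
The integrands have bounded denominators. For a fixed $m$, they depend only on the isomorphism class of the pair of $N$-modules $gT'/p^{m}gT\subset gT/p^{m}gT$. As $N$ is topologically finitely generated, there is a finite number $\nu$ of such classes, and $G_{p}$ permutes them by twisting. Each integral is therefore an average over an orbit with at most $\nu$ elements, and has bounded denominator.

$(3)$ For an $N_{p}$-stable lattice $\Lambda\subset U$, set
\[
f(\Lambda)=\int\sum_{i}\left(i-\frac{u}{2}\right)[\Gr^{i}\DD_{\iota}(\Lambda):\Gr^{i}\DD_{\iota}(\Lambda^{0})]\,d\iota.
\]
Along a step with quotient $S$, this changes by $\int d_{\iota}(S)\,d\iota-\frac{u}{2}\dim S$. The constituents of $S$ occur in $\Lambda^{0}/p\Lambda^{0}$ by the Brauer-Nesbitt theorem, so the change is zero by lemma~\ref{lem:balance}. Thus $f=0$. Finally $\eta=f+O(1/p)$ by lemma~\ref{lem:close}, and $h_{p}=f$ when $U=V_{p}$.
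\end{proof}

\subsection{The height bounds the Sen operator}

\subsubsection{~}

Summation by parts gives
\[
\eta_{\iota}(\Lambda)=\left(w-\frac{u}{2}\right)[\Lambda:\Lambda^{0}]-\sum_{i<w}[\Lambda_{\leq i}:\Lambda_{\leq i}^{0}],\qquad\Lambda_{\leq i}\eqd\Lambda_{\OO}\cap U_{\leq i,\iota}.
\]
The map $\Lambda\mapsto\Lambda_{\leq i}$ commutes with intersections. For two lattices $A,B\subset U$, the \emph{defect}
\[
\epsilon_{\iota}(A,B)\eqd\eta_{\iota}(A)+\eta_{\iota}(B)-\eta_{\iota}(A+B)-\eta_{\iota}(A\cap B)
\]
is therefore equal to $\sum_{i<w}[(A+B)_{\leq i}:A_{\leq i}+B_{\leq i}]$. It is non-negative, and for all $i$,
\begin{equation}\label{eq:strict}
(A+B)_{\leq i}\subset p^{-\epsilon_{\iota}(A,B)}\left(A_{\leq i}+B_{\leq i}\right).
\end{equation}

\begin{prop}\label{prop:lower}
For every lattice $\Lambda\subset U$, we have $\eta(\Lambda)\geq-O(1/p)$.
\end{prop}
\begin{proof}
Choose $k$ with $p^{k}\Lambda^{0}\subset\Lambda\subset p^{-k}\Lambda^{0}$, and minimize $\eta$ over the finitely many lattices in this interval. Since defects are non-negative, the sum of two minimizers is a minimizer. There is thus a largest minimizer, and it is $G_{p}$-stable. Now apply parts $(1)$ and $(3)$ of proposition~\ref{prop:flat}.
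\end{proof}

\begin{lem}\label{lem:end}
For every lattice $T\subset V_{p}$, we have $\eta(\End(T))=2n\,\eta(T)$.
\end{lem}
\begin{proof}
Fix $\iota$ and set $x_{b}=[\Gr_{b}T:\Gr_{b}T_{p}^{0}]$. The Hodge-Tate filtration of $T_{\OO}$ is split over $\OO$, so $\Gr_{i}\End(T)=\oplus_{b-a=i}\Hom(\Gr_{a}T,\Gr_{b}T)$. Using (H1),
\[
\eta_{\iota}(\End(T))=\sum_{a,b}(b-a)(n_{a}x_{b}-n_{b}x_{a})=2n\sum_{b}\left(b-\frac{w}{2}\right)x_{b}=2n\,\eta_{\iota}(T).\qedhere
\]
\end{proof}

\subsubsection{~\label{sub:order}}

For a lattice $T\subset V_{p}$, consider the $G_{p}$-stable lattice
\[
\mathcal{A}(T)\eqd\bigcap_{g\in G_{K}}\End(gT)\subset\End(V_{p}).
\]
Its dual is the sum of the duals of the finitely many $\End(gT)$. By Nakayama's lemma, $n^{2}$ of them suffice. Hence there are $g_{1},\cdots,g_{n^{2}}\in G_{K}$ with $\mathcal{A}(T)=\cap_{j}\End(g_{j}T)$.

\begin{thm}\label{thm:main}
For every prime $p$ and every lattice $T\subset V_{p}$,
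\[
\theta_{p}(T)\leq2n^{3}\kappa\,h_{p}(T)+O(1/p).
\]
\end{thm}
\begin{proof}
Set $B_{j}=\End(g_{j}T)$ and $A_{j}=B_{1}\cap\cdots\cap B_{j}$, so that $A_{n^{2}}=\mathcal{A}(T)$. Let
\[
\epsilon_{\iota}=\sum_{j=2}^{n^{2}}\epsilon_{\iota}(A_{j-1},B_{j})\geq0.
\]
The sum telescopes. Since $\eta$ is $G_{p}$-invariant, lemma~\ref{lem:end}, proposition~\ref{prop:lower} and (\ref{eq:heta}) give
\[
\int\epsilon_{\iota}\,d\iota=\sum_{j}\eta(B_{j})-\eta(\mathcal{A}(T))-\sum_{j\geq2}\eta(A_{j-1}+B_{j})\leq2n^{3}h_{p}(T)+O(1/p).
\]
Every $G_{K}$-orbit of embeddings therefore contains an $\iota$ such that
\[
\epsilon_{\iota}\leq2n^{3}\kappa\,h_{p}(T)+O(1/p).
\]
Fix such an $\iota$. Let $\mathfrak{u}=\End(V_{p})_{\leq-1,\iota}$ be the space of endomorphisms of $V_{p,C}$ which lower the Hodge-Tate filtration. Splitting this filtration on $(g_{j}T)_{\OO}$, we obtain a grading operator
\[
\Theta_{j}\in(\Theta_{\iota}+\mathfrak{u})\cap B_{j,\OO}.
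\]

We show by induction that $\Theta_{\iota}+\mathfrak{u}$ meets $p^{-s_{j}}A_{j,\OO}$, where $s_{1}=0$ and $s_{j}=s_{j-1}+\epsilon_{\iota}(A_{j-1},B_{j})$. For $j=1$ we take $\Theta_{1}$. Suppose that $\Theta'\in\Theta_{\iota}+\mathfrak{u}$ lies in $p^{-s_{j-1}}A_{j-1,\OO}$. Then
\[
\Theta'-\Theta_{j}\in\mathfrak{u}\cap p^{-s_{j-1}}(A_{j-1}+B_{j})_{\OO}.
\]
By (\ref{eq:strict}), $\Theta'-\Theta_{j}=x+y$ with $x\in\mathfrak{u}\cap p^{-s_{j}}A_{j-1,\OO}$ and $y\in\mathfrak{u}\cap p^{-s_{j}}B_{j,\OO}$. The element $\Theta'-x=\Theta_{j}+y$ of $\Theta_{\iota}+\mathfrak{u}$ then lies in $p^{-s_{j}}A_{j,\OO}$, as desired.

We have found $\Theta''\in(\Theta_{\iota}+\mathfrak{u})\cap p^{-\epsilon_{\iota}}\mathcal{A}(T)_{\OO}$. Its component of weight $0$ is $\Theta_{\iota}$. Since $\mathcal{A}(T)$ is $G_{p}$-stable, lemma~\ref{lem:proj} yields
\[
\Theta_{\iota}\in p^{-\epsilon_{\iota}-O(1/p)}\mathcal{A}(T)_{\OO}.
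\]
By definition of $\mathcal{A}(T)$, it follows that $\theta_{\iota g}(T)=\theta_{\iota}(gT)\leq\epsilon_{\iota}+O(1/p)$ for all $g\in G_{K}$. This proves the required bound on the whole orbit of $\iota$.
\end{proof}

\section{Proofs of the theorems\label{sec:proofs}}

\subsection{Lattices with a small Sen operator}

Set $\beta_{p}=\max\{\frac{1}{2},\theta_{p}(T_{p}^{0})\}$. For large $p$, proposition~\ref{prop:gap} says that $\beta_{p}=\frac{1}{2}$, and that $\theta_{p}(T)\leq\beta_{p}$ if and only if $T$ is $N_{p}$-stable.

\begin{lem}\label{lem:hull}
Fix $p$.
\begin{enumerate}
\item There is a subset $\mathcal{X}$ of $\End(T_{p}^{0})$ which spans $\mathfrak{n}_{p}$ over $\Q_{p}$, such that for $s\in\mathbb{N}$ and any lattice $T$,
\[
\theta_{p}(T)\leq\beta_{p}+s\iff p^{s}\mathcal{X}\subset\End(T).
\]
\item For each $s$, these lattices are stable under a common inertial subgroup.
\item If $\theta_{p}(T)\leq\beta_{p}+s$, there is a lattice $T'$ with $\theta_{p}(T')\leq\beta_{p}$ and $p^{n^{2}s}T'\subset T\subset T'$.
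\end{enumerate}
\end{lem}
\begin{proof}
$(1)$ For each $\iota$, choose a finite dimensional $\Q_{p}$-subspace $H\subset C$ such that $\Theta_{\iota}\in\End(V_{p})\otimes H$. Choose a $\Z_{p}$-basis $(c_{j})$ of $H\cap p^{-\beta_{p}}\OO$ and write $\Theta_{\iota}=\sum X_{\iota,j}\otimes c_{j}$. For any lattice $\Lambda\subset\End(V_{p})$, we have $\Theta_{\iota}\in p^{-\beta_{p}}\Lambda_{\OO}$ if and only if all $X_{\iota,j}$ belong to $\Lambda$. By Sen's theorem, the $X_{\iota,j}$ span the Lie algebra of $\rho_{p}(I_{\iota})$. Take $\mathcal{X}=\{X_{\iota,j}\}_{\iota,j}$.

$(2)$ The intersection of their stabilizers in $G_{p}$ is closed and normal. By $(1)$, it contains the exponentials of all small enough elements in the Lie algebra of any $\rho_{p}(I_{\iota})$.

$(3)$ The $\Z_{p}$-algebra $R\subset\End(T_{p}^{0})$ generated by $\mathcal{X}$ is free of rank $\leq n^{2}$. The words of length $\leq n^{2}$ in $\mathcal{X}$ thus span $R/pR$, and then $R$ itself. Hence $p^{n^{2}s}R\subset\End(T)$, and we may take $T'=RT$.
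\end{proof}

\subsection{Discriminants}

Let $T=(T_{p})_{p}$ belong to the geometric isogeny class. For $\iota:\overline{K}\hookrightarrow C$, set $L_{\iota}=\iota(K_{T})\Qbr$, with absolute ramification index $e_{\iota}$. Then
\[
\log\rd(K_{T})=\sum_{p}\delta_{p}\log p\qquad\mbox{with}\qquad\delta_{p}=\int\delta(L_{\iota})\,d\iota,
\]
and by \cite[III, \S6]{Se},
\begin{equation}\label{eq:serre}
1-e_{\iota}^{-1}\leq\delta(L_{\iota})\leq1+v(e_{\iota}).
\end{equation}
We write $h_{p}=h_{p}(T_{p})$. We set $\vartheta_{p}=\theta_{p}(T_{p})$ if this number exceeds $\frac{1}{2}$, and $\vartheta_{p}=0$ otherwise.

\begin{prop}\label{prop:compare}
There are constants $c\geq1$ and $b_{p}\geq0$, independent of $T$ and with $b_{p}=0$ for large $p$, such that for all $p$ and $x\in\{h_{p},\delta_{p}\}$,
\[
c^{-1}\vartheta_{p}-b_{p}\leq x\leq c\vartheta_{p}+b_{p}.
\]
\end{prop}
\begin{proof}
If $p$ is large and $\vartheta_{p}=0$, then $T_{p}$ is $N_{p}$-stable. Thus $h_{p}=0$ by proposition~\ref{prop:flat}, and $\delta_{p}=0$ by (H2). For large $p$, we may therefore assume that $\vartheta_{p}>\frac{1}{2}$. The lower bound for $h_{p}$ then follows from theorem~\ref{thm:main}, for all $p$.

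Let $s\in\mathbb{N}$ be minimal with $\theta_{p}(T_{p})\leq\beta_{p}+s$, so that $s\leq2\vartheta_{p}$. Lemma~\ref{lem:hull} gives a lattice $T'$ with $p^{n^{2}s}T'\subset T_{p}\subset T'$, which is stable under an inertial subgroup $N$ independent of $T$. For large $p$ we may take $N=N_{p}$. By proposition~\ref{prop:flat}, $h_{p}(T')$ is bounded, and zero for large $p$. The upper bound for $h_{p}$ follows from (\ref{eq:hlip}).

The stabilizer of $T_{p}$ in $N$ contains the kernel of the action on $T'/p^{n^{2}s}T'$, which has index at most $p^{n^{4}s}$. By (H2), $I_{\iota}$ acts on $\prod_{q\neq p}V_{q}$ through a group of pro-order prime to $p$. Hence $v(e_{\iota})\leq n^{4}s+b_{p}'$, where $b_{p}'$ is independent of $T$ and $\iota$, and zero for large $p$. By (\ref{eq:serre}), this gives the upper bound for $\delta_{p}$.

Finally let $Z$ be the set of all $\iota$ with $\theta_{\iota}(T_{p})=\theta_{p}(T_{p})$, and let $g_{1},\cdots,g_{n^{2}}$ be as in~\ref{sub:order}. For every $\iota$, we have
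\[
\max_{g\in G_{K}}\theta_{\iota g}(T_{p})=\max_{j}\theta_{\iota g_{j}}(T_{p}).
\]
The sets $Zg_{j}^{-1}$ therefore cover a $G_{K}$-orbit, and $Z$ has measure at least $1/(n^{2}\kappa)$. For $\iota\in Z$, (\ref{eq:different}) gives $\vartheta_{p}\leq\delta(L_{\iota})+w+1$. If $p$ is large, $T_{p}$ is not $I_{\iota}$-stable by proposition~\ref{prop:gap}. Then $\delta(L_{\iota})\geq\frac{1}{2}$ by (\ref{eq:serre}), and $\vartheta_{p}\leq(2w+3)\delta(L_{\iota})$. Integrating over $Z$ gives the lower bound for $\delta_{p}$.
\end{proof}

\subsubsection{Proof of theorem~\ref{thm:A}}

Multiply the inequalities of proposition~\ref{prop:compare} by $\log p$ and sum over $p$. Both $h(T)$ and $\log\rd(K_{T})$ lie between
\[
c^{-1}\sum_{p}\vartheta_{p}\log p-b\quad\mbox{and}\quad c\sum_{p}\vartheta_{p}\log p+b,
\]
where $b=\sum b_{p}\log p$ is finite.\qed

\subsubsection{Proof of theorem~\ref{thm:B}}

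If $h(T)\leq B$, then $\sum\vartheta_{p}\log p\leq c(B+b)$. A nonzero $\vartheta_{p}$ exceeds $\frac{1}{2}$. So outside a finite set of primes depending only on $B$, we have $\vartheta_{p}=0$ and $h_{p}=0$. For each prime in this set, $\theta_{p}(T_{p})$ is bounded. By lemma~\ref{lem:hull}$(2)$ and proposition~\ref{prop:flat}$(2)$, there are finitely many possibilities for $h_{p}$.\qed

\subsection{The Northcott property}

\subsubsection{Proof of theorem~\ref{thm:C}}

$(2)\Rightarrow(1)$ is clear, since $T^{0}$ has finitely many sublattices of each index.

$(1)\Rightarrow(3)$ Suppose that $V'\subset V_{p}$ is a nonzero proper $\mathfrak{n}_{p}$-stable subspace. The lattices $(V'\cap T_{p}^{0})+p^{j}T_{p}^{0}$ with $j\geq0$ are pairwise non-homothetic and stable under $\mathcal{X}$. Their heights are bounded by lemma~\ref{lem:hull} and proposition~\ref{prop:flat}, so $(1)$ fails. If $p$ is large and $T_{p}^{0}/pT_{p}^{0}$ is reducible under $N_{p}$, there is a lattice of height $0$ strictly between $pT_{p}^{0}$ and $T_{p}^{0}$. If this happens for infinitely many $p$, then $(1)$ fails again.

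$(3)\Rightarrow(2)$ The lattices $T'$ with $\theta_{p}(T')\leq\beta_{p}$ are those stable under $\mathcal{X}$. As $\mathcal{X}$ acts irreducibly on $V_{p}$, they form finitely many homothety classes. For large $p$ they are $N_{p}$-stable, hence homothetic to $T_{p}^{0}$ by Nakayama's lemma. Lemma~\ref{lem:hull}$(3)$ now gives
\[
\log\deg(T)\leq2n^{3}\sum_{p}\vartheta_{p}\log p+O(1),
\]
and we conclude by proposition~\ref{prop:compare}.\qed

\subsubsection{Proof of corollary~\ref{cor:D}}

We check condition $(3)$. The Lie algebra of $G_{p}$ acts absolutely irreducibly on $V_{p}$, so it is reductive, and $\mathfrak{n}_{p}$ is one of its ideals. Thus $V_{p,C}$ is a sum of $m$ copies of an irreducible $\mathfrak{n}_{p,C}$-module. Since $\Theta_{\iota}\in\mathfrak{n}_{p,C}$, the integer $m$ divides every $n_{i}$. Hence $m=1$.

For large $p$, the module $\overline{V}=T_{p}^{0}\otimes\overline{\F}_{p}$ is irreducible under $G_{K}$, hence semi-simple under $N_{p}$. The group $G_{K}$ permutes its isotypic components. This permutation action has degree $\leq n$ and is unramified above $p$. It is also unramified at the other finite places, where inertia acts on $\overline{V}$ through a $p$-group, because $p>n$. By Hermite's theorem, it is trivial on $G_{K'}$ for a finite extension $K'$ of $K$ which does not depend on $p$. So for almost all $p$, $\overline{V}$ is a sum of $m$ copies of an irreducible $N_{p}$-module.

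The Jordan-H\"older multiplicities of the $I_{\iota}$-module $T_{p}^{0}/pT_{p}^{0}$ are then divisible by $m$. By additivity, so are the integers $m_{i}(T_{p}^{0}/pT_{p}^{0})=n_{i}$ of~\ref{sub:FL}. Hence again $m=1$.\qed

\end{document}
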